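\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CL}{\mathcal L}
\newcommand{\FS}{\mathfrak S}
\newcommand{\FF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\wt}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title{Stokes constants of the non-commutative Painlev\'e I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

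\begin{abstract}
The trans-series solution of Painlev\'e I still makes sense when its two parameters do not commute. It then has one instanton for every word in two letters, and it specializes to the scalar, the matrix and the quantum Painlev\'e I equations. We compute all of its Stokes constants. The Stokes automorphism is the time-one flow of the trace of a dilogarithm, whose argument is built from a Gamma function and the Drinfeld associator. In particular, all multiple zeta values arise from these constants. We give three applications: (a) the monodromy data and a connection formula for the oscillatory solutions of matrix Painlev\'e I of any size, (b) a proof, to all orders in the Planck constant, that the Stokes automorphism of quantum Painlev\'e I is conjugation by the quantum dilogarithm, and (c) a proof of the asymptotics of the $k$-instantons of Painlev\'e I predicted by Garoufalidis, Its, Kapaev and Mari\~no.
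\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Painlev\'e I equation and its instantons}

The Painlev\'e I equation
\begin{equation}\label{PI}
-\tfrac16u''+u^2=z
\end{equation}
has a formal solution at infinity with two parameters $a$ and $b$. With $x=z^{5/4}$ and $A=8\sqrt3/5$, it reads
\begin{equation}\label{scalar}
u=z^{1/2}\Bigl(1+\sum_{k,m\ge0}a^kb^m\,v_{k|m}(x)\Bigr),\qquad
v_{k|0}=e^{-kAx}x^{-k/2}\sum_{n\ge0}u_{n,k}\,x^{-n}\quad(k\ge1),
\end{equation}
where $u_{0,1}=1$ and $v_{k|m}$ carries the exponential $e^{-(k-m)Ax}$. These series diverge. The numbers which describe the jumps of their Borel sums are the \emph{Stokes constants}. The first of them,
\begin{equation}\label{S1}
S_1=-i\,\frac{3^{1/4}}{2\sqrt\pi},
\end{equation}
was found by the isomonodromy method; see \cite{Ka1,Tak,Ka2}. Garoufalidis, Its, Kapaev and Mari\~no \cite{GIKM} determined the large $n$ behavior of $u_{n,1}$ and predicted that of $u_{n,k}$ for all $k$. Their prediction involves the sectors $v_{k|1}$ and a second constant $S_{-1}$, which they evaluated numerically.

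The whole infinite family of Stokes constants was studied in \cite{ASV}. Baldino, Schiappa, Schwick and Vega \cite{BSSV} obtained a closed form for it from an analysis of large orders. Van Spaendonck and Vonk \cite{SV} recovered this form by exact WKB analysis, following Takei \cite{Tak}. A version with a dilogarithm was derived from topological recursion in \cite{IM,IT}, under summability assumptions.

All of this concerns a scalar unknown. However, \eqref{PI} makes sense for $u$ in any associative algebra, and it keeps its Lax pair there \cite{BS}. For matrices it contains the Calogero--Painlev\'e I system with any number of particles \cite{BCR}. When $[u',u]$ is central it is the Heisenberg equation of quantum Painlev\'e I; see for example \cite{BST}. Monodromy spaces of non-commutative Painlev\'e II equations are described in \cite{BCR,Bob}, and quantum Stokes matrices of linear systems in \cite{Xu}. We are not aware of a computation of the non-linear Stokes phenomenon of \eqref{PI} in the matrix or the quantum case. We carry it out in the free algebra, which contains all cases at once.

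\subsection{The non-commutative trans-series}\label{sub.nc}

Let $a$ and $b$ be non-commuting letters. A word $w$ has a length $|w|$ and a \emph{weight} $\wt w$, which is the number of its letters $a$ minus the number of its letters $b$. Equation \eqref{PI} has a formal solution
\begin{equation}\label{free}
u=z^{1/2}(1+v),\qquad v=\sum_w v_w(x)\,w,\qquad v_w\in e^{-\wt wAx}\,\BC[[x^{-1/2}]][\log x].
\end{equation}
We normalize it so that the coefficients of $x^{-1/2}e^{-Ax}$ and $x^{-1/2}e^{Ax}$ in $v$, without logarithms, are exactly $a$ and $b$. If the letters commute, we get back \eqref{scalar}.

Each $v_w$ is resurgent, and has Borel sums $v^\pm_w$ in the sectors $|\arg x\mp\frac\pi2|<\pi$. Write $v^\pm(a,b)=\sum v_w^\pm w$, and let $\FF$ be the algebra of formal series in $a,b$ whose weights are bounded above. We show in Section \ref{sec.trans} that there is a unique substitution automorphism $\FS$ of $\FF$, such that $\FS-1$ lowers weights and
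\begin{equation}\label{stokes}
v^-(a,b)=v^+(\FS a,\FS b).
\end{equation}
This is the \emph{Stokes automorphism}. Its logarithm is a sum
\[
\log\FS=\sum_{\ell\ge1}\Delta_\ell
\]
of derivations, where $\Delta_\ell$ lowers weights by $\ell$. In \'Ecalle's language, $\Delta_\ell v$ is the pointed alien derivative of $v$ at $\ell A$. The Stokes constants are the coefficients of $\Delta_\ell a$ and $\Delta_\ell b$. Those of the other Stokes rays follow by a symmetry; see Remark \ref{rem.sym}.

\subsection{The Stokes constants and the Drinfeld associator}

We use throughout the notation
\begin{equation}\label{notation}
g=(2/\sqrt3)^{1/2},\quad \kappa=96\sqrt3,\quad c=\gamma+\log\kappa,\qquad
X=g^2ab,\quad Y=g^2ba,\quad M=Y-X,
\end{equation}
where $\gamma$ is Euler's constant. The class of a word $w$ modulo cyclic rotations is denoted by $\Tr w$. The cyclic derivatives of a series $H$ of such classes are defined by $\delta H=\Tr(\delta a\,\partial_aH+\delta b\,\partial_bH)$.

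The Knizhnik--Zamolodchikov equation
\begin{equation}\label{KZ}
\frac{dG}{dr}=\Bigl(\frac Yr-\frac X{r-1}\Bigr)G
\end{equation}
has solutions $G_0\sim r^Y$ as $r\to0$ and $G_1\sim(1-r)^{-X}$ as $r\to1$. Their ratio
\[
\Phi=G_1^{-1}G_0=1+\zeta(2)[Y,X]+\cdots
\]
is the Drinfeld associator \cite{Dr}, evaluated at $(Y,-X)$. It equals $1$ if $X$ and $Y$ commute. Define
\begin{equation}\label{bold}
\bfa=i\sqrt{2\pi}\,g\;\Phi^{-1}a\,\frac{e^{i\pi Y}\kappa^{-Y}}{\Gamma(1-Y)},\qquad
\bfb=\sqrt{2\pi}\,g\;\frac{\kappa^{Y}}{\Gamma(1+Y)}\,b\,\Phi .
\end{equation}
The reflection formula for $\Gamma$ gives
\begin{equation}\label{reflection}
1+\bfb\bfa=e^{2\pi iY}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm.main}
For every $\ell\ge1$ we have $\Delta_\ell a=\partial_bH_\ell$ and $\Delta_\ell b=-\partial_aH_\ell$, where
\begin{equation}\label{Hl}
H_\ell=\frac{(-1)^{\ell-1}}{2\pi i\,g^2\ell^2}\,\Tr\bfb^\ell .
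\end{equation}
In other words, $\FS$ is the time-one flow of the Hamiltonian
\begin{equation}\label{H}
H=\frac{i\sqrt3}{4\pi}\,\Tr\Li_2(-\bfb).
\end{equation}
\end{theorem}

For example,
\[
H_1=S_1\Tr\Bigl(b+g^2c\,ab^2+g^4\zeta(2)\,a^2b^3+g^4\,\frac{c^2-3\zeta(2)}2\,abab^2+\cdots\Bigr).
\]
For commuting letters the associator disappears and \eqref{Hl} is the formula of \cite{BSSV,SV}, for which we claim no novelty. That formula involves only the values $\zeta(n)$. The non-commutative equation has many more periods.

\begin{corollary}\label{cor.mzv}
Let $\mathcal Z$ be the algebra generated over $\mathbb Q(\sqrt3)$ by all multiple zeta values. The coefficients of the series $i^{1-\ell}S_1^{\ell-2}H_\ell$ lie in $\mathcal Z[c]$, and those with $\ell=3$ generate $\mathcal Z[c]$ over $\mathbb Q(\sqrt3)$.
\end{corollary}

\subsection{The matrix Painlev\'e I equation}\label{sub.matrix}

Let $u$ be a solution of \eqref{PI} with values in a finite-dimensional algebra. Define $\alpha(x)$ and $\beta(x)$ by
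\begin{equation}\label{alphabeta}
u=z^{1/2}\bigl(1+x^{-1/2}(\alpha+\beta)\bigr),\qquad u'=2\sqrt3\,z^{3/4}x^{-1/2}(\beta-\alpha).
\end{equation}
For elements $a,b$ of the algebra, put
\begin{equation}\label{PQ}
P=x^{M/5}\,x^{X}a\,x^{-M/5},\qquad Q=x^{M/5}\,b\,x^{-X}x^{-M/5}.
\end{equation}
We call $\arg x=\pi/2$ the upper ray and $\arg x=-\pi/2$ the lower ray. We say that $u$ \emph{has parameters $(a,b)$} on one of them if, along it,
\begin{equation}\label{param}
\alpha=e^{-Ax}P+O(|x|^{-1/4}),\qquad \beta=e^{Ax}Q+O(|x|^{-1/4}),\qquad x\to\infty.
\end{equation}
The Stokes data of the linear problem attached to $u$ are encoded by two elements of the algebra, up to simultaneous conjugation. This \emph{monodromy pair} is defined in Section \ref{sub.pair}. The next theorem extends to matrices the parametrization of oscillatory solutions due to Kapaev \cite{Ka1}.

\begin{theorem}\label{thm.matrix}
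For every $d$ there is $\delta>0$ with the following property. Let $\Omega$ be the set of pairs $(a,b)$ of $d\times d$ matrices such that all eigenvalues of $X$ and $M$ have real part in $(-\delta,\delta)$.
\begin{itemize}
\item[(a)] For $(a,b)\in\Omega$ there are unique solutions $u^+(a,b)$ and $u^-(a,b)$ with parameters $(a,b)$ on the upper and on the lower ray, respectively. They depend holomorphically on $(a,b)$.
\item[(b)] Outside a proper analytic subset of $\Omega$, the monodromy pair of $u^+(a,b)$ is $(\bfa,\bfb)$.
\item[(c)] For $(a,b)$ near $(0,0)$, the solution $u^-(a,b)$ continues across the sector $|\arg x|<\pi/2$ to $u^+(a',b')$, where $(a',b')$ is the image of $(a,b)$ under the time-one flow of \eqref{H}.
\end{itemize}
\end{theorem}

The set $\Omega$ is unbounded; it contains, for instance, all pairs with $b=ia^*$.

\subsection{The quantum Painlev\'e I equation}

Let $\mathcal W$ be the quotient of $\FF$ in which $M$ is central, and write $h$ for the image of $M$. This is a completed Weyl algebra with a formal Planck constant. In it the series \eqref{free} satisfies $[u',u]=6h$.

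\begin{theorem}\label{thm.quantum}
Let $q=e^{i\pi h}$. On $\mathcal W$, the derivation $\Delta_\ell$ is the commutator with $(-1)^{\ell-1}\bfb^\ell/(\ell(q^\ell-q^{-\ell}))$. Thus $\FS(y)=E_q(\bfb)\,y\,E_q(\bfb)^{-1}$, where
\[
E_q(\bfb)=\exp\sum_{\ell\ge1}\frac{(-1)^{\ell-1}\,\bfb^\ell}{\ell\,(q^\ell-q^{-\ell})}.
\]
\end{theorem}

For $|q|<1$ one has $E_q(y)=\prod_{j\ge1}(1+q^{2j-1}y)^{-1}$, the quantum dilogarithm of \cite{FK}. Quantum dilogarithms were predicted in \cite{AMP} to govern the resurgence of refined topological strings. In our setting the denominators $q^\ell-q^{-\ell}$ come from the first variation of the associator.

\subsection{The asymptotics of the $k$-instantons}

Return to the scalar series \eqref{scalar}. Following \cite{GIKM}, define $\mu_{n,k+1}$ for $k\ge1$ by
\begin{equation}\label{vk1}
v_{k|1}=g^2(k-1)\log x\;v_{k-1|0}+e^{-(k-1)Ax}x^{-(k+1)/2}\sum_{n\ge0}\mu_{n,k+1}\,x^{-n}.
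\end{equation}

\begin{theorem}\label{thm.asym}
Let $\psi=\Gamma'/\Gamma$. For fixed $k\ge1$ and $n\to\infty$ we have, to all orders,
\begin{equation}\label{asym}
\begin{aligned}
u_{n,k}\sim{}&\frac{S_1}{2\pi i}\sum_{l\ge0}\Bigl((k+1)u_{l,k+1}+(-1)^{n+l}\mu_{l,k+1}\Bigr)\frac{\Gamma(n-l-\frac12)}{A^{n-l-1/2}}\\
&+\frac{k-1}{2\pi i}\sum_{l\ge0}(-1)^{n+l}u_{l,k-1}\frac{\Gamma(n-l+\frac12)}{A^{n-l+1/2}}
\Bigl(S_{-1}-\tfrac2{\sqrt3}S_1\bigl(\psi(n-l+\tfrac12)-\log A\bigr)\Bigr),
\end{aligned}
\end{equation}
where the second line is absent for $k=1$, and
\begin{equation}\label{Sminus}
S_{-1}=-\tfrac2{\sqrt3}\bigl(\gamma+\log(96\sqrt3)\bigr)S_1 .
\end{equation}
\end{theorem}

This is the prediction of \cite[Sec.~5.1]{GIKM}, which was proved there for $k=1$. The number \eqref{Sminus} is, up to normalization, one of the constants found in \cite{BSSV}.

\subsection{Plan of the proof}

The proof of Theorem \ref{thm.main} has three steps.
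\begin{itemize}
\item[(a)] Modulo long words, the trans-series sums to a genuine solution with values in a finite-dimensional algebra. Its parameters on the two rays differ by $\FS$ (Section \ref{sec.trans}).
\item[(b)] We solve the direct monodromy problem on each ray (Section \ref{sec.mon}). The WKB scheme, with a simple and a double turning point, is that of \cite{Ka1,Tak}. The new point is that the WKB amplitude obeys \eqref{KZ} on the spectral curve.
\item[(c)] The two computations determine the action of $\FS$ on $\Tr X$. Since $\FS$ preserves $[a,b]$, this single trace determines $\FS$ (Section \ref{sec.stokes}).
\end{itemize}
The applications are proved in Section \ref{sec.app}.

\section{The trans-series and its Borel sums}\label{sec.trans}

\subsection{The formal solution}

In terms of $v(x)$, Equation \eqref{PI} is
\begin{equation}\label{veq}
v''+\frac{v'}x-\frac{4(1+v)}{25x^2}=A^2\Bigl(v+\frac{v^2}2\Bigr).
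\end{equation}
Let $v_\emptyset\in x^{-2}\BC[[x^{-2}]]$ be its power series solution. For a non-empty word $w$ we must solve
\begin{equation}\label{hier}
\CD v_w=\frac{A^2}2\sum_{w=w'w''}v_{w'}v_{w''},\qquad
\CD=\partial_x^2+\frac1x\partial_x-\frac4{25x^2}-A^2(1+v_\emptyset),
\end{equation}
where $w'$ and $w''$ are non-empty. Put $e(w)=|\wt w|$ if $\wt w\ne0$, and $e(w)=2$ otherwise.

\begin{lemma}\label{lem.formal}
The system \eqref{hier} has a unique solution with
\[
v_w\in e^{-\wt wAx}x^{-e(w)/2}\,\BC[[x^{-1}]][\log x]
\]
and with the normalization of Section \ref{sub.nc}. The terms of $v$ of order $x^{-1/2}$ are $x^{-1/2}(e^{-Ax}P+e^{Ax}Q)$, with $P$ and $Q$ as in \eqref{PQ}.
\end{lemma}

\begin{proof}
The number $e(w')+e(w'')-e(w)$ is even and non-negative, and it is at least $2$ if $\wt w=\pm1$. For $\wt w\neq\pm1$, the operator $\CD$ has the leading coefficient $(\wt w^2-1)A^2$ on the indicated space, so it is invertible. For $\wt w=\pm1$, it acts on $e^{\mp Ax}x^{-1/2}f$ by $f\mapsto\mp2Af'+f''+O(x^{-2})f$. This maps $\BC[[x^{-1}]][\log x]$ onto $x^{-1}\BC[[x^{-1}]][\log x]$ with a one-dimensional kernel, which the normalization removes. Induction on $|w|$ gives the first claim.

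Let $P$ and $Q$ denote for now the leading coefficients in weights $1$ and $-1$. By \eqref{hier}, the coefficients of $x^{-1}$ in weights $2$, $0$, $-2$ are $P^2/6$, $-(PQ+QP)/2$ and $Q^2/6$. The terms of order $x^{-3/2}$ in weights $\pm1$ then give
\begin{equation}\label{PQeq}
x\frac{dP}{dx}=\frac{g^2}5\bigl(3PQP+P^2Q+QP^2\bigr),\qquad
x\frac{dQ}{dx}=-\frac{g^2}5\bigl(3QPQ+Q^2P+PQ^2\bigr).
\end{equation}
The right hand sides are $g^2PQP+\frac15[g^2[Q,P],P]$ and $-g^2QPQ+\frac15[g^2[Q,P],Q]$. The series \eqref{PQ} satisfy $g^2[Q,P]=M$ and $g^2PQ=x^{M/5}Xx^{-M/5}$. Hence they solve \eqref{PQeq}, with the value $(a,b)$ at $\log x=0$.
\end{proof}

\begin{remark}\label{rem.sym}
Equation \eqref{veq} is invariant under $x\mapsto e^{i\pi}x$. By Lemma \ref{lem.formal}, this acts on $v$ as the substitution
\[
(a,b)\mapsto-i\,e^{i\pi M/5}\bigl(b\,e^{-i\pi X},\;e^{i\pi X}a\bigr)e^{-i\pi M/5}.
\]
So $\FS$ determines the Stokes automorphisms on all the rays $\arg x\in\pi\BZ$.
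\end{remark}

\subsection{Borel sums}

Consider the power series in $1/x$ whose Borel transforms converge, continue along every path that avoids $A\BZ$, and grow at most exponentially in closed sectors without real directions. The series $v_\emptyset$ and $x^{1/2}e^{Ax}v_a$ are of this kind \cite{Cos,Del}. So is $x^{1/2}e^{-Ax}v_b$, by the symmetry $x\mapsto-x$. Together with $x^{\pm1/2}$, $\log x$ and $e^{\pm Ax}$, such series generate an algebra that is stable under differentiation and integration. Borel summation in a non-real direction is a homomorphism of differential algebras on it \cite{MS,Del}.

The Wronskian of $v_a$ and $v_b$ is $2A/x$, so $\CD y=f$ is solved by
\begin{equation}\label{voc}
y(x)=\frac1{2A}\int^x\bigl(v_b(x)v_a(x')-v_a(x)v_b(x')\bigr)\,x'f(x')\,dx'.
\end{equation}
By induction, every $v_w$ belongs to this algebra. Its two sums $v_w^\pm$ satisfy \eqref{hier} and have the asymptotic expansion $v_w$ for $|\arg x\mp\frac\pi2|<\pi$.

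Let $\CA_N$ be the quotient of $\BC\langle a,b\rangle$ by the words of length at least $N$, and let $\fm$ be its maximal ideal. Since $\FS a$ will have a constant term, we have to evaluate $v^+$ at a first argument which is not nilpotent.

\begin{lemma}\label{lem.conv}
Let $a'\in\CA_N$ and $b'\in\fm$. For large $|x|$ with $0\le\arg x\le\pi/2$, the series $v^+(a',b')=\sum v_w^+\,w(a',b')$ converges to a solution of \eqref{veq}. For each $k$, the words of weight at least $k$ contribute $O(|x|^N|x^{-1/2}e^{-Ax}|^k)$ to it and to its derivative. The solution has parameters $(a',b')$ on the upper ray.
\end{lemma}

\begin{proof}
Let $m(w)$ be the number of letters $b$ in $w$. Only words with $m(w)<N$ contribute, and finitely many of them have weight at most $1$. Choose $R\ge1$ so that $v_\emptyset^+$ has no poles in the region $|x|\ge R$, $0\le\arg x\le\pi/2$. Since \eqref{hier} is linear in $v_w$, all $v_w^+$ are holomorphic there. Let $n_w$ be the supremum over this region of
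\[
\bigl(|v_w^+|+|\partial_xv_w^+|\bigr)\,|x|^{-m(w)}\,|x^{-1/2}e^{-Ax}|^{-\wt w}.
\]
It is finite by Lemma \ref{lem.formal}, because logarithms occur only if $m(w)>0$.

If $\wt w\ge2$, then $v_w^+$ is given by \eqref{voc} with $x'=x+\tau$, where $\tau$ runs from $+\infty$ to $0$. Indeed, the difference solves the homogeneous equation and decays faster than $v_a^+$. We have $1\le|x'/x|\le1+\tau$, and the kernel and its $x$-derivative are $O((1+\tau)^{1/2}e^{A\tau})$. The right hand side of \eqref{hier} supplies a factor $(1+\tau)^Ne^{-2A\tau}$. Therefore
\[
n_w\le C\sum_{w=w'w''}n_{w'}n_{w''},\qquad\wt w\ge2,
\]
with $C\ge1$ depending only on $N$. It follows that $n_w\le c_{|w|}$, where $c_j=C\sum_{0<i<j}c_ic_{j-i}$ and $c_1$ is large enough to account for the words of weight at most $1$. This is the Catalan recursion, so $c_j$ grows exponentially. The number of words of length $j$ and the norms of $w(a',b')$ also grow at most exponentially, and $|w|\le\wt w+2N$. Since $x^{-1/2}e^{-Ax}\to0$ in the region, convergence and the tail estimate follow. The last claim follows from the tail estimate and Lemma \ref{lem.formal}.
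\end{proof}

For the generators $a,b$ of $\CA_N$, the sum $v^-(a,b)$ is finite. It has parameters $(a,b)$ on the lower ray.

\subsection{The Stokes automorphism}

\begin{proposition}\label{prop.S}
There are unique series
\[
\FS a=a+(\text{terms of weight}\le0),\qquad \FS b=b+(\text{terms of weight}\le-2),
\]
such that \eqref{stokes} holds in every $\CA_N$ for large positive $x$. They satisfy $[\FS a,\FS b]=[a,b]$.
\end{proposition}

\begin{proof}
The difference of two scalar solutions of \eqref{veq} which are $O(x^{-2})$ as $x\to+\infty$ satisfies a linear equation, with solutions asymptotic to $x^{-1/2}e^{\pm Ax}$. Hence $v^-_\emptyset-v_\emptyset^+=(S+o(1))x^{-1/2}e^{-Ax}$ for some $S$, and for the same reason $v_\emptyset^-=v^+(S,0)$. This settles $N=1$, with $a'=a+S$ and $b'=b$.

Suppose that polynomials $a',b'$ of the required form satisfy $v^-(a,b)=v^+(a',b')$ in $\CA_N$. In $\CA_{N+1}$ the difference is $\sum_{|w|=N}y_ww$, where $y_w$ solves the linearization of \eqref{veq} at $v^+(S,0)$. Thus
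\[
y_w=p_w\,\frac{\partial v^+}{\partial a}(S,0)+p'_w\,\frac{\partial v^+}{\partial b}(S,0)
\]
with constants $p_w,p'_w$. The two termwise derivatives converge by Lemma \ref{lem.conv}, and are asymptotic to $x^{-1/2}e^{-Ax}$ and $x^{-1/2}e^{Ax}$.

Every word $w'$ satisfies $w'(a',b')=w'+(\text{lower weights})$. So the coefficient of $w$ in $v^+(a',b')$ is $v_w^++O(x^Ce^{-(\wt w+1)Ax})$. Since $v_w^+$ and $v_w^-$ have the same expansion, $e^{\wt wAx}y_w$ decays faster than any power of $x$. Hence $p'_w=0$ unless $\wt w\le-2$, and $p_w=0$ unless $\wt w\le0$. Add $\sum p_ww$ to $a'$ and $\sum p'_ww$ to $b'$. This removes the difference, because $w\fm=\fm w=0$ in $\CA_{N+1}$, and completes the induction.

Uniqueness holds because $P$ and $Q$ are polynomials in $\log x$ in $\CA_N$, so a solution determines its parameters. Finally, $[u',u]=4\sqrt3\,[\beta,\alpha]$ is constant by \eqref{PI}. Its limits along the two rays are $4\sqrt3\,[b,a]$ and $4\sqrt3\,[\FS b,\FS a]$.
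\end{proof}

A series in $\FF$ has finitely many terms of each degree in $b$, and $\FS$ does not lower this degree. So $\FS$ acts on $\FF$ and on its cyclic words. As $\FS-1$ lowers weights, $\FS$ is an automorphism and $\log\FS$ is a derivation.

\section{The monodromy data}\label{sec.mon}

\subsection{The linear problem and its monodromy pair}\label{sub.pair}

Let $u$ solve \eqref{PI} in a finite-dimensional algebra $\CA$. A direct computation, which uses only $(u^2)'=uu'+u'u$, shows that the equations
\begin{equation}\label{lax}
\frac{\partial\Psi}{\partial\lambda}=-\frac13\begin{pmatrix}u'/2&\lambda-u\\ \lambda^2+\lambda u+u^2-3z&-u'/2\end{pmatrix}\Psi,\qquad
\frac{\partial\Psi}{\partial z}=\begin{pmatrix}0&1\\ \lambda+2u&0\end{pmatrix}\Psi
\end{equation}
are compatible. Their solutions $\Psi\in\CA^2$ form a free right $\CA$-module of rank two.

For $j\in\BZ/5$, let $\CL_j$ be the submodule of solutions which decay in the sector $|\arg\lambda-2\pi j/5|<\pi/5$. By block diagonalization at an irregular singularity \cite[Ch.~IV]{Was}, applied to the form \eqref{Zeq} below, $\CL_j$ has complex dimension $\dim\CA$. In closed subsectors its elements are $O(\exp(-C|\lambda|^{5/2}))$ with $C>0$, and all other solutions grow. The second equation in \eqref{lax} changes sizes only by factors $\exp O(|\lambda|^{1/2})$. So $\CL_j$ can be computed at any value of $z$. This is Sibuya's description of the Stokes data \cite{Sib}.

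Suppose that in some basis the five submodules are generated by the columns
\begin{equation}\label{pair}
\CL_2:\binom10,\qquad\CL_{-1}:\binom01,\qquad\CL_{-2}:\binom11,\qquad\CL_0:\binom1{R_0},\qquad\CL_1:\binom{-R_1}1.
\end{equation}
Then we call $(R_0,R_1)$ a \emph{monodromy pair} of $u$. It is unique up to simultaneous conjugation. We write $\Tr$ for the projection $\CA\to\CA/[\CA,\CA]$.

\begin{theorem}\label{thm.mon}
Let $u$ be a solution in $\CA_N$ with parameters $(a,b)$ on the upper ray, where now $a\in\CA_N$ and $b\in\fm$ are arbitrary. Then $u$ has a monodromy pair $(R_0,R_1)$, and a sequence of conjugates of this pair converges to $(\bfa,\bfb)$. In particular $R_1\in\fm$, and $\Tr f(R_0,R_1)=\Tr f(\bfa,\bfb)$ for every non-commutative polynomial $f$.
\end{theorem}

The proof occupies the rest of this section. We study the first equation in \eqref{lax} at a point $x$ far out on the upper ray. We write $O^*(f)$ for $O(f\log^C|x|)$ with some $C$, and $f\approx f'$ for $f-f'=O^*(|x|^{-1/8})$.

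Conjugating the coefficients of the equation by $x^{-M/5}$ does not change its monodromy pairs. After this conjugation, $g^2\alpha\beta$ and $g^2\beta\alpha$ differ from $g^2ab$ and $g^2ba$ by $O^*(|x|^{-1/4})$. \emph{Until the end of this section} we put $X=g^2\alpha\beta$ and $Y=g^2\beta\alpha$, and we form $G_0$, $G_1$ and $\Phi$ with these elements. They are bounded, their scalar parts are $O(|x|^{-1/4})$, and $Y-X$ is nilpotent. Moreover $\alpha,\beta=O^*(1)$, and
\begin{equation}\label{limits}
e^{Ax}\alpha\,x^{-Y}\to a,\qquad e^{-Ax}x^Y\beta\to b .
\end{equation}

\subsection{The Knizhnik--Zamolodchikov equation on the spectral curve}

Put
\begin{equation}\label{gauge}
\lambda=z^{1/2}(3t^2-2),\qquad
\Psi=t^{-1/2}\begin{pmatrix}1&1\\ \sqrt3z^{1/4}t&-\sqrt3z^{1/4}t\end{pmatrix}Z,\qquad
\theta(t)=2\sqrt3\,t^3-\tfrac{6\sqrt3}5\,t^5,
\end{equation}
with the principal branch of $t^{-1/2}$. Note that $\theta'=6\sqrt3\,t^2(1-t^2)$ and $\theta(1)=A/2$. Let $\sigma_3=\operatorname{diag}(1,-1)$ and $\rho=(\alpha+\beta)^2/\sqrt3$. Substituting \eqref{alphabeta} in \eqref{lax} gives
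\begin{equation}\label{Zeq}
\frac{dZ}{dt}=\bigl((x\theta'-\rho)\sigma_3+V\bigr)Z,
\end{equation}
where $V$ is off-diagonal, with
\begin{align*}
V_{12}&=2\sqrt3\,x^{1/2}t\bigl((1-t)\alpha-(1+t)\beta\bigr)-\rho+\frac1{2t},\\
V_{21}&=2\sqrt3\,x^{1/2}t\bigl((1+t)\alpha-(1-t)\beta\bigr)+\rho+\frac1{2t}.
\end{align*}
Let $T$ be off-diagonal with $T_{12}=-V_{12}/(2x\theta')$ and $T_{21}=V_{21}/(2x\theta')$. Then $x\theta'[\sigma_3,T]=-V$, and $Z=(1+T)W$ leads to
\[
\frac{dW}{dt}=\Bigl(x\theta'\sigma_3+(1+T)^{-1}\bigl(VT-\rho\sigma_3(1+T)-T'\bigr)\Bigr)W .
\]
The matrix $VT-\rho\sigma_3$ is diagonal. The part of its first entry of order $x^0$ is
\[
\frac1{\sqrt3}\Bigl(\alpha^2+\beta^2-\frac{1-t}{1+t}\,\alpha\beta-\frac{1+t}{1-t}\,\beta\alpha-(\alpha+\beta)^2\Bigr)
=\frac Y{t-1}-\frac X{t+1}=:\omega(t),
\]
and that of its second entry is $-\omega(-t)$. Hence
\begin{equation}\label{Weq}
\frac{dW}{dt}=\Bigl(x\theta'\sigma_3+\operatorname{diag}\bigl(\omega(t),-\omega(-t)\bigr)+E\Bigr)W,\qquad
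E=O^*\Bigl(\frac{|x|^{-1/2}}{|t-1|^2}+\frac{|x|^{-1/2}}{|t+1|^2}\Bigr).
\end{equation}
The estimate is uniform when $t$ stays away from $0$ and $|t\pm1|$ is at least a constant times $|x|^{-3/8}$. Indeed, near $t=\pm1$ we have
\[
T=O^*\bigl(|x|^{-1/2}|t\mp1|^{-1}\bigr),\qquad T'=O^*\bigl(|x|^{-1/2}|t\mp1|^{-2}\bigr),\qquad VT=O^*\bigl(|t\mp1|^{-1}\bigr).
\]
For large $t$ we have $VT=O^*(1)$, while $T$, $T'$ and the omitted part of $VT$ are $O^*(|x|^{-1/2}|t|^{-2})$.

The equation $F'=\omega F$ is \eqref{KZ} in the variable $r=(1-t)/2$. We use its solution
\[
F(t)=G_0\Bigl(\frac{1-t}2\Bigr)
\]
on the plane cut along $(-\infty,-1]$ and $[1,\infty)$. As $t\to1$ we have
\begin{equation}\label{Fnear1}
F(t)=(1+O(r))\,r^Y,\qquad F(-t)=(1+O(r))\,r^{-X}\Phi .
\end{equation}
Thus $F^{\pm1}=O^*(1)$ on bounded parts of the region above. At infinity $F^{\pm1}$ grows at most like a power of $\log|t|$, because the exponent $Y-X$ is nilpotent.

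\subsection{The recessive solutions}

Since $x=i|x|$, we have $\operatorname{Re}(x\theta)=-|x|\operatorname{Im}\theta$. All critical values of $\theta$ are real. So $\theta^{-1}(\mathbb R)$ cuts the plane into ten domains $U_j$, $j\in\BZ/10$, each mapped conformally onto a half-plane. We number them so that $U_j$ contains the direction $\arg t=(2j-1)\pi/10$ at infinity. This direction corresponds to $\arg\lambda=2\pi j/5$. We have $U_{j+5}=-U_j$, and $\operatorname{Im}\theta>0$ on $U_j$ exactly when $j$ is even.

The graph $\theta^{-1}(\mathbb R)$ has no cycles, by the maximum principle. It therefore consists of the real axis, four arcs from $0$ to infinity, and two arcs from each of $\pm1$ to infinity. Consequently:
\begin{itemize}
\item $U_2$ and $U_{-1}$ lie above and below the interval $(0,1)$;
\item $U_1$ and $U_0$ lie above and below $(1,\infty)$;
\item $U_{-2},U_{-1},U_2,U_3$ are consecutive around $0$.
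\end{itemize}

Fix $j\in\{0,\pm2\}$. Consider a path which comes from infinity in $U_j$ along the preimage of a vertical line, and along which $\operatorname{Re}(x\theta)$ does not decrease. Put $\mathcal F=\operatorname{diag}(F(t),F(-t))$ and $W=e^{x\theta}\mathcal Fy$, and let $e_1,e_2$ be the standard columns. We solve \eqref{Weq} by the Volterra equation
\[
y(t)=e_1+\int_\infty^t\operatorname{diag}\bigl(1,e^{-2x(\theta(t)-\theta(t'))}\bigr)\,(\mathcal F^{-1}E\mathcal F\,y)(t')\,dt' .
\]
The exponential has modulus at most $1$. We need two kinds of endpoints.
\begin{itemize}
\item[(i)] A fixed point of $U_j$, or of a neighbor of $U_j$ in the list $U_{-2},U_{-1},U_2,U_3$. A path exists because $\theta$ identifies the union of two neighbors with two half-planes glued along an interval. It does not depend on $x$.
\item[(ii)] A point $1\pm|x|^{-3/8}$ on the boundary of $U_j$. We use the preimage of a vertical half-line. Since $\theta-A/2$ has a double zero at $1$, the integral of $|t-1|^{-2}$ along it is $O(|x|^{3/8})$.
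\end{itemize}
In both cases the integral of $\|\mathcal F^{-1}E\mathcal F\|$ is $O^*(|x|^{-1/8})$, so $y\approx e_1$. The resulting solution is characterized by $y\to e_1$ at infinity in $U_j$, so it does not depend on the path. For $j=\pm1$ we argue in the same way with $-\theta$ and $e_2$.

We obtain solutions $Z_j$ of \eqref{Zeq}, $|j|\le2$, which at the points (i) and (ii) satisfy
\begin{equation}\label{wkb}
e^{-x\theta}Z_j\approx e_1F(t)\quad(j=0,\pm2),\qquad e^{x\theta}Z_j\approx e_2F(-t)\quad(j=\pm1).
\end{equation}
The solution $Z_j$ decays at infinity in $U_j$. It generates a free module, since one entry of $y$ is invertible. By counting dimensions, $Z_j$ generates $\CL_j$.

\subsection{The simple turning point}

At a fixed point of $U_{-1}$, formula \eqref{wkb} applies to $Z_2$, $Z_{-1}$ and $Z_{-2}$. It shows that $Z_{-2},Z_{-1}$ is a basis, and that
\[
Z_2=Z_{-2}\,k+Z_{-1}\,k',\qquad k\approx1 .
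\]
To find $k'$, take a point $t\in U_{-2}$ on the negative imaginary axis. There \eqref{wkb} applies to $Z_{-2}$ and $Z_{-1}$. It applies to $Z_2$ at the point $e^{i\pi}t\in U_3$, which has the same $\lambda$. Since $\Psi$ is entire in $\lambda$, formula \eqref{gauge} shows that $Z(t)$ is $-i$ times the column $Z(e^{i\pi}t)$ with its entries exchanged. Hence $e^{x\theta(t)}Z_2(t)\approx-i\,e_2F(-t)$, and $k'\approx-i$.

We now fix the basis
\begin{equation}\label{basis}
f=Z_2,\qquad f'=-Z_{-1}k'=iZ_{-1}\bigl(1+O^*(|x|^{-1/8})\bigr).
\end{equation}
Then $\CL_2$, $\CL_{-1}$ and $\CL_{-2}$ are generated by $f$, $f'$ and $f+f'$, as required in \eqref{pair}.

\subsection{The double turning point}

Put $s=\frac12(\kappa x)^{1/2}(t-1)$, so that $r=-s(\kappa x)^{-1/2}$ and $x\theta=Ax/2-s^2/4+O(|x||t-1|^3)$. On the real segment $|t-1|\le|x|^{-3/8}$ we compare \eqref{Zeq} with
\begin{equation}\label{model}
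\frac{dy}{ds}=\begin{pmatrix}-s/2&-g\beta\\ g\alpha&s/2\end{pmatrix}y .
\end{equation}
In the variable $t$, the two coefficient matrices differ by $O^*(|x||t-1|^2+|x|^{1/2}|t-1|+1)$. The integral of this over the segment is $O^*(|x|^{-1/8})$.

We use the following properties of the parabolic cylinder functions \cite[Ch.~16]{WW}:
\begin{gather}
D_\nu'+\tfrac s2D_\nu=\nu D_{\nu-1},\qquad D_\nu'-\tfrac s2D_\nu=-D_{\nu+1},\notag\\
D_\nu(s)=s^\nu e^{-s^2/4}\bigl(1+O(s^{-2})\bigr),\qquad|\arg s|\le\pi/2,\notag\\
D_\nu(s)=e^{\mp i\pi\nu}D_\nu(-s)+\frac{\sqrt{2\pi}}{\Gamma(-\nu)}\,e^{\mp i\pi(\nu+1)/2}D_{-\nu-1}(\pm is).\label{Dconn}
\end{gather}
They are holomorphic and locally uniform in $\nu$, so we may substitute elements of $\CA_N$ for $\nu$. Since $\alpha Y=X\alpha$ and $\beta X=Y\beta$, the system \eqref{model} has the solutions
\[
y_0=\binom{D_Y(s)}{-g\alpha D_{Y-1}(s)},\qquad
y_2=\binom{D_Y(-s)}{g\alpha D_{Y-1}(-s)},\qquad
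y_{\pm1}=\binom{\pm ig\beta D_{-X-1}(\mp is)}{D_{-X}(\mp is)} .
\]
Applying \eqref{Dconn} to each entry gives
\begin{equation}\label{yconn}
y_0\,e^{i\pi Y}=y_2-y_{-1}\,\sqrt{2\pi}\,g\alpha\,\frac{e^{i\pi Y/2}}{\Gamma(1-Y)},\qquad
y_1\,e^{i\pi X}=y_{-1}+y_2\,i\sqrt{2\pi}\,g\beta\,\frac{e^{i\pi X/2}}{\Gamma(1+X)} .
\end{equation}

On the segment $s$ is a real multiple of $e^{i\pi/4}$, so all four solutions are $O^*(1)$. At the left end, the matrix $(y_2,y_{-1})$ is close to a diagonal matrix whose inverse is $O^*(1)$. Modulo $\fm$ its determinant is constant. As $\fm$ is nilpotent, its inverse is $O^*(1)$ on the whole segment. By Gronwall's inequality, solutions of \eqref{Zeq} and \eqref{model} of size $O^*(1)$ which agree in the sense of $\approx$ at one end agree in this sense at $t=1$.

At the left end, \eqref{wkb}, \eqref{Fnear1} and \eqref{basis} give
\[
f\approx e_1\,e^{Ax/2-s^2/4}\,r^Y,\qquad f'\approx i\,e_2\,e^{-Ax/2+s^2/4}\,r^{-X}\Phi,
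\]
whereas $y_2\approx e_1(-s)^Ye^{-s^2/4}$ and $y_{-1}\approx e_2(-s)^{-X}e^{i\pi X/2}e^{s^2/4}$. So at $t=1$ we have
\begin{equation}\label{match}
f\approx y_2\,e^{Ax/2}(\kappa x)^{-Y/2},\qquad
f'\approx i\,y_{-1}\,e^{-Ax/2}e^{-i\pi X/2}(\kappa x)^{X/2}\Phi .
\end{equation}
The same comparison at the right end shows that $\CL_0$ and $\CL_1$ have generators whose values at $t=1$ are $\approx y_0$ and $\approx y_1$.

Insert \eqref{match} in \eqref{yconn}. We find that $\CL_0$ is generated by $f+f'R_0$ and $\CL_1$ by $f'-fR_1$, where
\[
R_0\approx i\sqrt{2\pi}\,g\,\Phi^{-1}\bigl(e^{Ax}\alpha x^{-Y}\bigr)\frac{e^{i\pi Y}\kappa^{-Y}}{\Gamma(1-Y)},\qquad
R_1\approx\sqrt{2\pi}\,g\,\frac{\kappa^Y}{\Gamma(1+Y)}\bigl(e^{-Ax}x^Y\beta\bigr)\Phi .
\]
For every large $x$ this is a monodromy pair of $u$. By \eqref{limits} it tends to $(\bfa,\bfb)$. This proves Theorem \ref{thm.mon}.\qed

\section{The Stokes constants}\label{sec.stokes}

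\subsection{Comparing the two rays}

From now on $a,b$ are again the generators, and $X,Y$ are given by \eqref{notation}.

\begin{proposition}\label{prop.trace}
Let $\Lambda=\Tr\log(1+\bfb)$. Then $\FS\Lambda=\Lambda$ and $\FS(\Tr X)=\Tr X+\Lambda/(2\pi i)$.
\end{proposition}

\begin{proof}
It suffices to work in $\CA_N$. By Proposition \ref{prop.S}, there is a solution $u$, defined for large $x$ with $|\arg x|\le\pi/2$, which has parameters $(a,b)$ on the lower ray and $(\FS a,\FS b)$ on the upper ray. Apply Theorem \ref{thm.mon} on the upper ray.

For $j\in\{0,\pm2\}$, let $\pi_j:\CL_1\to\CL_{-1}$ be the projection along $\CL_j$. In terms of the generators \eqref{pair},
\[
\pi_2=1,\qquad\pi_{-2}=1+R_1,\qquad\pi_0=1+R_0R_1 .
\]
The quantity $\chi(j,k)=\Tr\log(\pi_k^{-1}\pi_j)$ does not depend on the choice of generators. By the Baker--Campbell--Hausdorff formula, $\Tr\log$ is a homomorphism on $1+\fm$. Hence
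\begin{equation}\label{cocycle}
\chi(0,2)=\chi(0,-2)+\chi(-2,2).
\end{equation}
Theorem \ref{thm.mon}, Equation \eqref{reflection} and $\Tr X=\Tr Y$ give
\begin{equation}\label{up}
\chi(0,2)=2\pi i\,\FS(\Tr X),\qquad\chi(-2,2)=\FS\Lambda .
\end{equation}

Next let complex conjugation act on $\CA_N$, fixing $a$ and $b$. The solution $\overline{u(\bar z)}$ has parameters $(a,b)$ on the upper ray. Conjugation exchanges $\CL_j$ with $\CL_{-j}$, and $\pi_j$ with $\pi_{-j}^{-1}$. So the invariant $\chi(j,k)$ of this solution is $-\overline{\chi(-j,-k)}$. Since $X$ and $\bfb$ have real coefficients, Theorem \ref{thm.mon} gives
\begin{equation}\label{down}
\chi(0,-2)=2\pi i\Tr X,\qquad\chi(-2,2)=\Lambda .
\end{equation}
The proposition follows from \eqref{cocycle}, \eqref{up} and \eqref{down}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

By Proposition \ref{prop.S}, each $\Delta_\ell$ annihilates $[a,b]$. Such a derivation is Hamiltonian, as observed by Kontsevich \cite{Kon}. Here is the argument. The identity $\Delta_\ell[a,b]=0$ says that
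\[
b\,(\Delta_\ell a)-a\,(\Delta_\ell b)=(\Delta_\ell a)\,b-(\Delta_\ell b)\,a .
\]
So the left hand side is unchanged when the first letter of each word is moved to the end. Let $\Theta_n$ be its part of length $n$, and put $H_\ell=\sum_n\frac1n\Tr\Theta_n$. Then $\partial_bH_\ell=\Delta_\ell a$ and $\partial_aH_\ell=-\Delta_\ell b$.

Since $H_\ell$ has weight $-\ell$, Euler's identity gives
\[
\Delta_\ell\Tr X=g^2\Tr\bigl(b\,\partial_bH_\ell-a\,\partial_aH_\ell\bigr)=g^2\ell\,H_\ell .
\]
On the other hand, $(\FS-1)^2\Tr X=0$ by Proposition \ref{prop.trace}, so
\[
(\log\FS)\Tr X=(\FS-1)\Tr X=\frac1{2\pi i}\sum_{\ell\ge1}\frac{(-1)^{\ell-1}}\ell\Tr\bfb^\ell .
\]
The series $\bfb$ has weight $-1$. Comparing the terms of weight $-\ell$ gives \eqref{Hl}.\qed

\begin{remark}
We did not use the value \eqref{S1}. The theorem gives $(i\sqrt{2\pi}\,g)^{-1}$ for the constant term of $\FS a$, and this is $S_1$.
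\end{remark}

\subsection{Multiple zeta values}

\begin{proof}[Proof of Corollary \ref{cor.mzv}]
Put $\Xi=\Phi\,\kappa^Y/\Gamma(1+Y)$, regarded as a series in free letters $X,Y$. By \eqref{Hl},
\[
i^{1-\ell}S_1^{\ell-2}H_\ell=\ell^{-2}\Tr(\Xi\,b)^\ell .
\]
The coefficients of $\Phi$ are rational combinations of multiple zeta values, and every multiple zeta value occurs among them up to sign \cite{LM}. Also $\Phi=1$ if $X=0$ or $Y=0$, and
\[
\frac{\kappa^Y}{\Gamma(1+Y)}=\exp\Bigl(cY-\sum_{n\ge2}\frac{\zeta(n)}n(-Y)^n\Bigr).
\]
Hence the coefficients of $\Xi$ generate $\mathcal Z[c]$. It remains to recover them from $\Tr(\Xi b)^3$.

Let $\Xi_n$ be the part of $\Xi$ of degree $n\geq1$. The part of $\Tr(\Xi b)^3$ with $n$ letters $a$ is $3\Tr(\Xi_nb^3)$, plus terms which involve only $\Xi_m$ with $m<n$. Let $w$ be a word of length $n$ in $X,Y$. In the cyclic word $\Tr(wb^3)$, exactly one gap between successive letters $a$ contains three or more letters $b$. The other gaps contain none for a factor $YX$ of $w$, two for $XY$, and one for $XX$ or $YY$. So the cyclic word determines $w$, except that it does not distinguish $X^n$ from $Y^n$. The coefficient of $X^n$ in $\Xi$ is zero, and we recover $\Xi_n$ by induction.
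\end{proof}

\section{The matrix, quantum and scalar equations}\label{sec.app}

\subsection{Proof of Theorem \ref{thm.matrix}}

In the variables \eqref{alphabeta}, Equation \eqref{PI} reads
\[
\frac{d\alpha}{dx}=-A\alpha-x^{-1/2}\Bigl(\frac A4(\alpha+\beta)^2+\frac15\Bigr)+\frac\beta{10x},\qquad
\frac{d\beta}{dx}=A\beta+x^{-1/2}\Bigl(\frac A4(\alpha+\beta)^2-\frac15\Bigr)+\frac\alpha{10x}.
\]
We put it in normal form. Add to $\alpha$ and $\beta$ non-commutative polynomials of degree $2$ times $x^{-1/2}$, and of degree $3$ times $x^{-1}$. At these two orders, this removes all monomials of weight different from $1$ in the first equation and different from $-1$ in the second. No term of order $x^{-1/2}$ survives. The surviving terms of order $x^{-1}$ are those of \eqref{PQeq}, because the formal solution of Lemma \ref{lem.formal} satisfies the new system. The remainder is $O(|x|^{-3/2}(1+\|\alpha\|+\|\beta\|)^4)$, provided that $\alpha,\beta=o(|x|^{1/2})$.

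Write the new unknowns as $(e^{-Ax}P,e^{Ax}Q)$, where now $(a,b)$ in \eqref{PQ} depends on $x$. On compact subsets of $\Omega$, the map $(a,b)\mapsto(P,Q)$ and its derivatives are $O(|x|^{2\delta})$. Its Jacobian is $1$, because \eqref{PQeq} is Hamiltonian. So on either ray the system becomes
\[
\frac d{dx}(a,b)=O(|x|^{-3/2+C\delta}),
\]
where $C$ depends only on $d$ and the right hand side is holomorphic in $(a,b)$. For small $\delta$, Picard iteration from infinity gives a unique solution with a prescribed limit in $\Omega$. It depends holomorphically on the limit and satisfies \eqref{param}. Conversely, for small $\delta$ the inverse function theorem shows that any solution satisfying \eqref{param} has this form, with the limit $(a,b)$. This proves (a).

The same uniqueness argument applies to matrices over $\BC[\epsilon]/(\epsilon^N)$. Map $\CA_N$ to this algebra by sending the generators to $\epsilon a$ and $\epsilon b$. The solutions of Section \ref{sec.trans} then map to the Taylor polynomials in $\epsilon$ of the solutions $u^\pm$ with the corresponding parameters.

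The submodules $\CL_j$ depend holomorphically on $(a,b)$. The monodromy pair is defined outside an analytic subset of $\Omega$, where a transversality condition fails. This subset does not contain $(0,0)$, by Theorem \ref{thm.mon} with $N=1$. The same theorem for all $N$ shows that the traces of a word in $(R_0,R_1)$ and of the same word in $(\bfa,\bfb)$ have equal Taylor series at the origin. The set $\Omega$ is star-shaped, and $\bfa,\bfb$ are holomorphic on it for $\delta<1/2$. So these traces agree wherever they are defined. The map $(a,b)\mapsto(\bfa,\bfb)$ is invertible near the origin, so $(\bfa,\bfb)$ is irreducible outside a proper analytic subset. An irreducible pair is determined up to conjugation by the traces of its words. This proves (b).

The function $H$ is holomorphic near $\{b=0\}$, and its flow maps $(0,0)$ to $(S_1,0)$ in time one. So the time-one map is holomorphic near the origin. Its Taylor series is $\FS$, by Theorem \ref{thm.main}. Continue $u^-(a,b)$ to the upper ray along a fixed large arc on which $u^-(0,0)$ has no poles. By Proposition \ref{prop.S}, the result has the same Taylor series in $(a,b)$ as $u^+(a',b')$. This proves (c).\qed

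\subsection{Proof of Theorem \ref{thm.quantum}}

The derivations $\Delta_\ell$ annihilate $M$, so they descend to $\mathcal W$. An element $y\in\mathcal W$ of weight $k$ satisfies $[X,y]=khy$. Although $\Phi=1$ in $\mathcal W$, the cyclic derivatives in Theorem \ref{thm.main} are taken before passing to the quotient. We therefore need the first variation of $\Phi$.

Let $\xi$ be a new letter, and vary $\delta a=-\xi a$, $\delta b=b\xi$. Then
\begin{equation}\label{var}
g^2\,\delta H_\ell=\Tr(\xi\,\Delta_\ell X),\qquad\delta Y=0,\qquad\delta X=[X,\xi].
\end{equation}
We want the image of $\Delta_\ell X$ in $\mathcal W$, so we may let $h$ commute with everything. Put $\tau=\operatorname{ad}X=\operatorname{ad}Y$. Both $G_0$ and $G_1$ equal $G=r^Y(1-r)^{-X}$. Write $\delta G_j=G\eta_j$. By \eqref{KZ},
\[
\frac{d\eta_j}{dr}=\tau\,r^{-\tau}(1-r)^{\tau-1}\xi,\qquad \eta_0(0)=0,\qquad\eta_1=\bigl(1-(1-r)^\tau\bigr)\xi+o(1)\quad(r\to1).
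\]
So $\delta\Phi=\eta_0-\eta_1$ is obtained by applying to $\xi$ a function of $\tau$ which is holomorphic near $0$. For $0<\tau<1$ we can evaluate this function at $r=1$, by Euler's Beta integral. The result is
\[
\delta\Phi=\Bigl(\frac{\pi\tau}{\sin\pi\tau}-1\Bigr)\xi .
\]
By \eqref{bold} we have $\delta\bfb=\bfb(\xi+\delta\Phi)$. Since $\tau\bfb^\ell=-\ell h\,\bfb^\ell$, it follows that
\[
\delta\Tr\bfb^\ell=\ell\,\frac{\pi\ell h}{\sin\pi\ell h}\,\Tr(\xi\,\bfb^\ell).
\]
Now \eqref{Hl} and \eqref{var} give
\[
\Delta_\ell X=\frac{(-1)^{\ell-1}h}{q^\ell-q^{-\ell}}\,\bfb^\ell=\Bigl[\frac{(-1)^{\ell-1}\bfb^\ell}{\ell(q^\ell-q^{-\ell})},\,X\Bigr].
\]
Commutators in $\mathcal W$ are divisible by $h$, so this bracket defines a derivation of $\mathcal W$. Its difference $\Delta'$ with $\Delta_\ell$ annihilates $X$ and $h$, and lowers weights by $\ell$. Applying $\Delta'$ to $[X,y]=khy$ gives $\ell h\,\Delta'y=0$. Since $h$ is not a zero divisor, $\Delta'=0$.\qed

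\begin{problem}
Theorem \ref{thm.quantum} is an identity of power series in $h$. For a numerical $h$ one also expects Borel singularities due to tunneling, at multiples of $A/h$. Do they cancel the poles of $E_q$ at rational $h$, and combine with it into Faddeev's modular quantum dilogarithm?
\end{problem}

\subsection{Proof of Theorem \ref{thm.asym}}

Let $a$ and $b$ commute. By Lemma \ref{lem.formal}, adding a constant $\tau$ to $\log x$ has the same effect on $v$ as replacing $(a,b)$ by $(e^{\tau X}a,e^{-\tau X}b)$. The leading term of $v$ in weight $k\ge1$ is a multiple of $P^k$. These two facts give the form \eqref{vk1}.

Write $v_{k|m}=e^{-(k-m)Ax}x^{-(k+m)/2}\phi_{k|m}$. The equations for the $\phi_{k|m}$, and their normalization, are invariant under $x\mapsto-x$, $k\leftrightarrow m$, with the symbol $\log x$ kept fixed. Hence $\phi_{0|k}(x)=\phi_{k|0}(-x)$, and
\begin{equation}\label{phi1k}
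\phi_{1|k}(x)=-g^2(k-1)\,x\log x\;\phi_{0|k-1}(x)+\sum_{l\ge0}(-1)^l\mu_{l,k+1}x^{-l}.
\end{equation}

Theorem \ref{thm.main} gives $H_1=S_1\,b\,\kappa^X/\Gamma(1+X)=S_1(b+g^2c\,ab^2+\cdots)$. So $\Delta_1$ equals $S_1\partial/\partial a$ on $b=0$, and $S_1(\partial/\partial a-g^2c\,b^2\partial/\partial b)$ on $a=0$. Take the coefficients of $a^k$ and of $b^k$ in \eqref{stokes}. By Lemma \ref{lem.conv}, the terms of $\FS$ which lower weights by two or more contribute $O(x^Ce^{-2Ax})$ to the jumps of $\phi_{k|0}$ and $\phi_{0|k}$. Therefore, as $x\to+\infty$,
\begin{equation}\label{jumps}
\begin{aligned}
\phi^-_{k|0}-\phi^+_{k|0}&\sim S_1e^{-Ax}\,(k+1)\,x^{-1/2}\phi_{k+1|0},\\
\phi^-_{0|k}-\phi^+_{0|k}&\sim S_1e^{-Ax}\bigl(x^{-1/2}\phi_{1|k}-g^2c\,(k-1)\,x^{1/2}\phi_{0|k-1}\bigr).
\end{aligned}
\end{equation}

We conclude with the gluing argument of \cite{Ka2,GIKM}. For $|x|\ge R$, with $R$ large and fixed, let $\phi$ equal $\phi_{k|0}^+$ in the upper half-plane and $\phi^-_{k|0}$ in the lower one. It has the expansion $\sum u_{n,k}x^{-n}$ uniformly in all directions. So $u_{n,k}$ is the limit of $\frac1{2\pi i}\oint\phi\,x^{n-1}dx$ over circles of growing radius. Shrink the circle to $|x|=R$, and use $\phi^\pm_{k|0}(e^{\pm i\pi}x)=\phi^\mp_{0|k}(x)$ on the negative axis. This gives
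\[
u_{n,k}=\frac1{2\pi i}\int_R^\infty\Bigl(\phi^-_{k|0}-\phi^+_{k|0}+(-1)^n\bigl(\phi^-_{0|k}-\phi^+_{0|k}\bigr)\Bigr)x^{n-1}dx+O(R^n).
\]
Insert \eqref{jumps} and \eqref{phi1k}, truncated with a remainder $O(x^{-L}e^{-Ax})$. The remainder contributes $O(A^{-n}\Gamma(n-L))$. In the other terms we may extend the integration to $0$, at a cost $O(R^n)$, and use
\[
\int_0^\infty x^{p-1}e^{-Ax}dx=\frac{\Gamma(p)}{A^p},\qquad
\int_0^\infty x^{p-1}e^{-Ax}\log x\,dx=\frac{\Gamma(p)}{A^p}\bigl(\psi(p)-\log A\bigr).
\]
Since $L$ is arbitrary, we obtain \eqref{asym} with $S_{-1}=-g^2c\,S_1$.\qed

\begin{remark}
Equation \eqref{Sminus} gives
\[
\frac{S_{-1}}{2\pi i}=\frac{\gamma+\log(96\sqrt3)}{2\cdot3^{1/4}\,\pi^{3/2}}=0.38827868180528\ldots
\]
This agrees with the value $0.3882786818052856841\ldots$ obtained in \cite{GIKM} by Richardson extrapolation.
\end{remark}

\end{document}
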